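\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ot}{\otimes}
\newcommand{\tD}{\widetilde{\Delta}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sect}[2]{\par\vspace{0.5cm}\noindent{\bf #1.} {\it #2.}\par\nopagebreak\vspace{0.4cm}}
\newenvironment{stat}[1]{\par\medskip\noindent{\bf #1.} \itshape}{\par\medskip}
\newenvironment{pf}{\par\noindent{\bf Proof.}}{ $\bullet$\par\medskip}

\begin{document}

\begin{center}
{\Large\bf Belavin--Drinfeld triples classify\\[2mm] the twists of quantum groups}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
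\end{center}

\vskip 0.6cm
\centerline{\bf Abstract}
\vskip 0.3cm
\noindent
Let $G$ be a connected complex reductive group, and let $q\in\C^\times$ not be a root of unity. We prove that every Drinfeld twist of the corresponding quantum group is gauge equivalent to an explicit twist built from a Belavin--Drinfeld triple and a bicharacter. The triple and the alternation of the bicharacter form a complete invariant. The same classification holds at all but finitely many roots of unity. As applications we describe all Hecke symmetries with the classical Poincar\'e series, and we answer a question of Negron and of Davydov, Etingof and Nikshych on twists of small quantum groups, for roots of unity of large order.

\vskip 0.8cm
\noindent
{\bf 1.}
A {\it twist} of a quantum group is a natural family $J$ of invertible operators on the tensor products $V\ot V'$ of finite-dimensional modules, equal to $1$ if a factor is trivial, such that
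\begin{equation}\label{coc}
J_{12,3}\,J_{12}=J_{1,23}\,J_{23}.
\end{equation}
Here $J_{12,3}=(\Delta\ot 1)J$ and $J_{1,23}=(1\ot\Delta)J$. A twist turns the standard universal $R$-matrix $\cR$ into another solution $J_{21}^{-1}\cR J$ of the Yang--Baxter equation. Two twists are {\it gauge equivalent}, $J\sim J'$, if
\begin{equation}\label{gauge}
\Delta(u)\,J'=J\,(u\ot u)
\end{equation}
for a natural family $u$ of invertible operators. Twists are the Hopf $2$-cocycles on the quantized function algebra $\cO_q(G)$. Their classes are the isomorphism classes of fiber functors that preserve dimensions.

The theorem of Belavin and Drinfeld \cite{BD} has two halves: each triple $(\Gamma_1,\Gamma_2,\tau)$ gives non-skewsymmetric classical $r$-matrices, and there are no others. The first half was quantized explicitly by Hodges \cite{Ho} for disjoint triples and by Etingof, Schedler and Schiffmann \cite{ESS} in general. Isaev and Ogievetsky \cite{IO} used a modified basis to collect all Cartan factors into one bicharacter $\kappa$. The inverse of their twisting operator is a product
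\begin{equation}\label{prod}
J_{\tau,\kappa}=\kappa\,\Theta^{(1)}\Theta^{(2)}\Theta^{(3)}\cdots .
\end{equation}

We prove the quantum version of the second half. If $q\in\C^\times$ is not a root of unity, then {\it every} twist is gauge equivalent to a product (\ref{prod}), and we determine when two such products are equivalent (Theorem~1). The result persists for all but finitely many roots of unity (Theorem~2).

Over $\C[[\hbar]]$ the corresponding statement is known, because one can pass to the classical limit; see the introduction of \cite{Ne}, and \cite{KPS} for the related classification based on the Etingof--Kazhdan functor. A twist at a numerical value of $q$ comes with no classical limit. In this setting the earlier classifications known to us concern $SL_2$ \cite{Bi}, $SL_3$ and $GL_3$ \cite{Oh,EO}, invariant twists \cite{NT}, and unitary twists for $q>0$, $q\ne1$, which Neshveyev and Yamashita showed to come from the maximal torus \cite{NY}. For small quantum groups, twists of the type (\ref{prod}) were constructed by Negron \cite{Ne}, following \cite{EN}. It is asked in \cite{Ne,DEN} whether they give all twists up to the action of $G$. We show that they do when the order of $q$ is large.

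Sections 2 and 3 recall the modified basis and the twists (\ref{prod}). In Section 4 an arbitrary twist is brought to a triangular form, and in Section 5 this form is shown to have a nondegeneracy property. The classification is deduced in Section 6. Section 7 treats roots of unity, and Section 8 contains examples. Outside Section 7, $q$ is not a root of unity.

\sect{2}{Notation and the modified basis}

Let $G$ have weight lattice $X$, dominant weights $X^+$, simple roots $\Gamma$ and Weyl group $\cW$. Fix a $\cW$-invariant positive definite rational form on $X$ with $(\alpha,\alpha)\in2\Z$ for $\alpha\in\Gamma$. Fix also a value of $\log q$, so that $q^r$ is defined for rational $r$; it equals $1$ only for $r=0$. The {\it degree} of a weight $\mu$ is the integer $|\mu|=(2\rho,\mu)$.

Modules are finite-dimensional, of type 1, with weights in $X$, and $V[\mu]$ denotes a weight space. Let $V_\lambda$ be the simple module with highest vector $v_\lambda$ of weight $\lambda$, and $W_\lambda$ the simple module with lowest vector $w_\lambda$ of weight $-\lambda$. The dual weight covectors are $v_\lambda^*$ and $w_\lambda^*$. We call $\lambda$ {\it large} if all $(\lambda,\alpha)$, $\alpha\in\Gamma$, are large enough for the modules and degrees under discussion.

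Natural families of operators form the algebra $\widehat U=\prod_\lambda{\rm End}\,V_\lambda$. Functions on $X$ act through the weights, so $\widehat U$ contains the torus $\T=\Hom(X,\C^\times)$. Let $U\subset\widehat U$ be generated by $\T$ and the Chevalley generators, with
\[
\Delta(e_\alpha)=e_\alpha\ot K_\alpha+1\ot e_\alpha,\qquad
\Delta(f_\alpha)=f_\alpha\ot1+K_\alpha^{-1}\ot f_\alpha,\qquad K_\alpha=q^{(\alpha,\cdot)}.
\]
This is the coproduct of \cite{IO}. It is opposite to that of \cite{Lu}, our reference for standard facts. There are triangular decompositions $U\cong U^\mp\ot U^0\ot U^\pm$, where $U^0$ has basis $\T$. The $R$-matrix is $\cR=q^{(\cdot,\cdot)}\Theta^0$, with $\Theta^0=\sum_{\beta\in\N\Gamma}\Theta^0_\beta$. Each $\Theta^0_\beta\in U^+_\beta\ot U^-_{-\beta}$ is a nondegenerate tensor, and $\Theta^0_\alpha=(q_\alpha-q_\alpha^{-1})e_\alpha\ot f_\alpha$, where $q_\alpha=q^{(\alpha,\alpha)/2}$.

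A bicharacter $\kappa:X\times X\to\C^\times$ is a twist. Its {\it alternation} is $\omega(\mu,\nu)=\kappa(\mu,\nu)/\kappa(\nu,\mu)$. Put
\[
p(\mu,\nu)=q^{(\mu,\nu)}\omega(\mu,\nu),\qquad R^+_\beta=p(\cdot,\beta),\qquad R^-_\beta=p(\beta,\cdot)^{-1}.
\]
Both homomorphisms $X\to\T$, $\beta\mapsto R^\pm_\beta$, are injective, since $p(\beta,\beta)=q^{(\beta,\beta)}$. The modified generators of \cite{Ho,IO} are
\[
E_\alpha=e_\alpha\,\kappa(\cdot,\alpha),\qquad F_\alpha=(q_\alpha-q_\alpha^{-1})\,\kappa(\alpha,\cdot)^{-1}f_\alpha .
\]
For $\tD=\kappa^{-1}\Delta\kappa$ they satisfy
\begin{equation}\label{cop}
\tD(E_\alpha)=E_\alpha\ot R^+_\alpha+1\ot E_\alpha,\qquad
\tD(F_\alpha)=F_\alpha\ot1+R^-_\alpha\ot F_\alpha .
\end{equation}
Let $N^+$ and $N^-$ be the algebras generated by the $E_\alpha$ and by the $F_\alpha$. Their components $N^\pm_n$ of degree $\pm n$ have the same finite dimension.

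The $R$-matrix for $\tD$ is $p\,\Theta$, where
\[
\Theta=\kappa^{-1}\Theta^0\kappa=1+\sum_\alpha E_\alpha\ot F_\alpha+\dots
\]
is the canonical element of a nondegenerate pairing of $N^+$ with $N^-$. The pairing of two words in the generators depends only on the values $p(\alpha,\gamma)$ on the letters that occur. Let $\Theta^\pm$ be obtained from $\Theta_{13}$ by inserting $R^\pm_\beta$ as the middle factor of the component $\Theta_\beta$. The hexagon identities and the Yang--Baxter equation become
\begin{equation}\label{hex}
(\tD\ot1)\Theta=\Theta^+\Theta_{23},\quad (1\ot\tD)\Theta=\Theta^-\Theta_{12},\quad
\Theta_{12}\Theta^+\Theta_{23}=\Theta_{23}\Theta^-\Theta_{12}.
\end{equation}

The {\it first leg} of a two-fold tensor $Y$ is the span of the elements $(1\ot\varphi)Y$, where $\varphi$ runs over matrix coefficients. The {\it second leg} is defined in the same way.

\sect{3}{The twists attached to a triple}

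The results of this section are those of \cite{IO}; see also \cite{ESS}. We give proofs because we need them for all $\C^\times$-valued bicharacters.

A {\it Belavin--Drinfeld triple} is a bijection $\tau:\Gamma_1\to\Gamma_2$ between subsets of $\Gamma$ that preserves the form and has no cycles. The empty triple is allowed. We call $\kappa$ {\it compatible} with a bijection $\tau$ if $R^+_\alpha=R^-_{\tau\alpha}$ for $\alpha\in\Gamma_1$, that is,
\begin{equation}\label{comp}
\omega(\alpha-\tau\alpha,\mu)=q^{(\alpha+\tau\alpha,\mu)}\qquad(\alpha\in\Gamma_1,\ \mu\in X).
\end{equation}

\begin{stat}{Lemma 1}
A bijection $\tau$ has a compatible $\kappa$ if and only if it is a Belavin--Drinfeld triple. For such $\kappa$ we have $p(\tau\alpha,\tau\gamma)=p(\alpha,\gamma)$ for $\alpha,\gamma\in\Gamma_1$.
\end{stat}
\begin{pf}
Compatibility gives $p(\alpha,\gamma)=p(\tau\gamma,\alpha)^{-1}=p(\tau\alpha,\tau\gamma)$. Since $p(\alpha,\gamma)p(\gamma,\alpha)=q^{2(\alpha,\gamma)}$, the map $\tau$ is isometric. The sum $\beta$ of the roots in a cycle would satisfy $R^+_\beta=R^-_\beta$, whence $q^{2(\beta,\beta)}=1$, which is impossible.

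Conversely, for a triple the vectors $\alpha-\tau\alpha$ are linearly independent, and $(\alpha+\tau\alpha,\gamma-\tau\gamma)$ is skew in $\alpha,\gamma$. So there is a rational skew form $s$ with $s(\alpha-\tau\alpha,\cdot)=(\alpha+\tau\alpha,\cdot)$. Take $\kappa=q^{s/2}$.
\end{pf}

For compatible $\tau,\kappa$ put $T(F_\alpha)=F_{\tau\alpha}$ and $T'(E_{\tau\alpha})=E_\alpha$ for $\alpha\in\Gamma_1$, and send the other generators to zero. By Lemma 1 and the description of the pairing, this defines algebra endomorphisms of $N^-$ and $N^+$, and
\[
\Theta^{(k)}:=(1\ot T^k)\Theta=(T'^{\,k}\ot1)\Theta .
\]
This element is $1$ for large $k$. We define $J_{\tau,\kappa}$ by (\ref{prod}).

\begin{stat}{Proposition 1}
The element $J_{\tau,\kappa}$ is a twist.
\end{stat}
\begin{pf}
We must show that $\Phi=\Theta^{(1)}\Theta^{(2)}\cdots$ is a twist for $\tD$. By compatibility, for $i,j\ge0$,
\[
C_{ij}:=(T'^{\,i}\ot1\ot T^{j+1})\Theta^+=(T'^{\,i+1}\ot1\ot T^{j})\Theta^- .
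\]
Put $D_i=C_{i0}\Theta^{(1)}_{23}C_{i1}\Theta^{(2)}_{23}\cdots$. By (\ref{hex}),
\[
(\tD\ot1)\Phi=D_0,\qquad (1\ot\tD)\Phi=C_{00}\Theta^{(1)}_{12}C_{10}\Theta^{(2)}_{12}\cdots .
\]
Applying $T'^{\,i}\ot1\ot T^j$, $i,j\ge1$, to the last identity in (\ref{hex}) gives
\[
\Theta^{(j)}_{23}\,C_{i-1,j}\,\Theta^{(i)}_{12}=\Theta^{(i)}_{12}\,C_{i,j-1}\,\Theta^{(j)}_{23}.
\]
Hence $D_{i-1}\Theta^{(i)}_{12}=C_{i-1,0}\Theta^{(i)}_{12}D_i$. Since $D_i=\Phi_{23}$ for large $i$, iteration gives $D_0\Phi_{12}=(1\ot\tD)(\Phi)\,\Phi_{23}$.
\end{pf}

\sect{4}{The triangular form of a twist}

Let $J$ be an arbitrary twist. It is a tensor structure on the forgetful functor. The pivotal structure $q^{2\rho}$ of the category of modules induces an automorphism of this tensor functor, namely
\begin{equation}\label{g}
g=Q^{-1}S(Q)\,q^{2\rho},\qquad Q=m(S\ot1)J,
\end{equation}
where $S$ is the antipode and $m$ the multiplication. Thus $\Delta(g)J=J(g\ot g)$, and (\ref{gauge}) replaces $g$ by $u^{-1}gu$. Put $R=J_{21}^{-1}\cR J$ and $\check R={\rm flip}\circ R$. A tensor functor carries categorical traces to traces weighted by $g$. Therefore
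\begin{equation}\label{tr}
\tr_Vg=\tr_Vq^{2\rho},\qquad \tr_2\bigl((1\ot g)\check R\,|_{V_\lambda\ot V_\lambda}\bigr)=q^{c(\lambda)},
\end{equation}
where $c(\lambda)=(\lambda,\lambda)+|\lambda|$.

\begin{stat}{Proposition 2}
The eigenvalues of $g$ on $V$ are the numbers $q^{|\mu|}$, where $\mu$ runs over the weights of $V$ with multiplicities.
\end{stat}
\begin{pf}
Identify the representation ring with $\Z[X]^{\cW}$. Any homomorphism $\chi$ from it to $\C$ is evaluation at some $t\in\T$. If $|\chi(V)|\le\dim V$ for all $V$, then $t$ is unitary. Indeed, by Weyl's formula $\sum_w e^{nw\mu}$ is a signed sum of at most $\#\cW$ irreducible characters with highest weights $O(n)$. So $\sum_w t(w\mu)^n$ grows at most polynomially, and $t(\mu)$ has modulus at most $1$ for every $\mu\in X$.

The eigenvalues of $g$ generate a finitely generated subgroup of $\C^\times$. Write its elements uniquely as $\zeta a^m=\zeta a_1^{m_1}\cdots a_r^{m_r}$, with $\zeta$ a root of unity. Introduce variables $z_1,\dots,z_r$, and let $\chi_z(V)$ be the sum of the monomials $\zeta z^m$ over the eigenvalues $\zeta a^m$ of $g$ on $V$. Then $\chi_z$ is a ring homomorphism into Laurent polynomials over a ring of cyclotomic integers. The first paragraph applies to $\chi_z$ and its Galois conjugates whenever all $z_i$ have modulus $1$.

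Fix $V$, and apply $\chi_z$ to the coefficients of $\prod_\mu(y-e^\mu)^{\dim V[\mu]}$. We get a polynomial $D(y,z)$, monic in $y$. For $z$ in the unit torus, all roots of $D$ and of its Galois conjugates have modulus $1$. By Jensen's formula the product of these conjugates has Mahler measure $1$. Boyd's theorem \cite{Bo} says that an integer polynomial of Mahler measure $1$ is, up to a signed monomial, a product of cyclotomic polynomials evaluated at Laurent monomials. Hence the roots of $D$ have the form $\eta_jz^{n_j}$, with $\eta_j$ roots of unity and $n_j\in\mathbb Q^r$. In particular,
\begin{equation}\label{sum}
\chi_z(V)=\sum_{j=1}^{\dim V}\eta_jz^{n_j}.
\end{equation}

Set $z=a$, choosing logarithms of the $a_i$. By (\ref{tr}), the numbers $\eta_ja^{n_j}$ are the numbers $q^{|\mu|}$. If $n_j=n_k$, then the root of unity $\eta_j/\eta_k$ is a power of $q$, so it is $1$. Thus the absolute values of the coefficients of $\chi_z(V)$ add up to $\dim V$. Equality in the triangle inequality now shows that the $\dim V$ monomials defining $\chi_z(V)$ are exactly those in (\ref{sum}).
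\end{pf}

We call a twist {\it normal}, with bicharacter $\kappa$, if it has total degree zero and
\begin{equation}\label{norm}
J(v_\lambda\ot y)=\kappa\,(v_\lambda\ot y),\qquad (1\ot v_\lambda^*)J=(1\ot v_\lambda^*)\,\kappa
\end{equation}
for all $\lambda\in X^+$ and all modules in the other factor. The twists $J_{\tau,\kappa}$ are normal.

We shall use the parametrization of intertwiners by expectation values, as in \cite{EV}. Given $V$, a large $\lambda$, $x\in V[\mu]$ and $\xi\in V[\mu]^*\subset V^*$, there are unique morphisms
\begin{align*}
&\psi^\lambda_x:V_{\lambda+\mu}\to V\ot V_\lambda,&&(1\ot v_\lambda^*)\,\psi^\lambda_x v_{\lambda+\mu}=x,\\
&\phi^\lambda_\xi:V_\lambda\ot V\to V_{\lambda+\mu},&&v^*_{\lambda+\mu}\,\phi^\lambda_\xi(v_\lambda\ot\cdot)=\xi .
\end{align*}
All morphisms between these modules have this form.

\begin{stat}{Lemma 2}
Let $J,J'$ be normal, and let $u$ preserve degrees and satisfy (\ref{gauge}). Then $u$ is a function on $X$, and $\kappa,\kappa'$ have the same alternation.
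\end{stat}
\begin{pf}
We have $uv_\lambda=u_\lambda v_\lambda$ and $v_\lambda^*u=u_\lambda v_\lambda^*$ with nonzero scalars $u_\lambda$. Apply (\ref{gauge}) to $v_\lambda\ot y$, and then apply $v^*_{\lambda+\mu}\phi^\lambda_\xi$:
\[
u_{\lambda+\mu}\,\kappa'(\lambda,\mu)\,\xi(y)=u_\lambda\,\kappa(\lambda,\mu)\,\xi(uy).
\]
So $u$ acts on $V[\mu]$ by a scalar independent of $V$. Applying (\ref{gauge}) to $v_\lambda\ot v_\nu$ shows that $\kappa'/\kappa$ is symmetric.
\end{pf}

\begin{stat}{Proposition 3}
Every twist is equivalent to a normal twist with $g=q^{2\rho}$. The bicharacter may be replaced by any other with the same alternation.
\end{stat}
\begin{pf}
Give the generalized $q^n$-eigenspace of $g$ the {\it $g$-degree} $n$. By Proposition 2, the top $g$-degree of $V_\lambda$ is $|\lambda|$ and has multiplicity one. Choose a vector $\ell_\lambda$ spanning it. Let $\ell^*_\lambda$ be the covector that is $1$ on $\ell_\lambda$ and vanishes in lower $g$-degrees. Let $\iota$ and $\pi$ be the inclusion of $V_{\lambda+\nu}$ in $V_\lambda\ot V_\nu$ and the projection onto it, normalized by the highest vectors. The top $g$-degree of $V_\lambda\ot V_\nu$ also has multiplicity one, so
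\begin{equation}\label{top}
J(\ell_\lambda\ot\ell_\nu)=\kappa(\lambda,\nu)\,\iota\ell_{\lambda+\nu},\qquad
(\ell^*_\lambda\ot\ell^*_\nu)J^{-1}=\kappa(\lambda,\nu)^{-1}\ell^*_{\lambda+\nu}\pi
\end{equation}
for a $2$-cocycle $\kappa$ on $X^+$. The corresponding extension of $X^+$ by $\C^\times$ is a cancellative Ore monoid. Its group of fractions is a central extension of the lattice $X$. Such an extension is determined by its commutator, and is represented by any bicharacter with that alternation. After rescaling the $\ell_\lambda$ we may therefore take $\kappa$ to be any of these bicharacters.

For large $\lambda,\nu$ define linear maps $u_\lambda:V\to V$ and $u'_\nu:V^*\to V^*$ by
\begin{align*}
u_\lambda(x)&=\kappa(\mu,\lambda)\,(1\ot\ell^*_\lambda)\,J^{-1}\psi^\lambda_x\,\ell_{\lambda+\mu}, && x\in V[\mu],\\
u'_\nu(\xi)&=\kappa(\nu,\mu')^{-1}\,\ell^*_{\nu+\mu'}\,\phi^\nu_\xi\,J(\ell_\nu\ot\cdot), && \xi\in V[\mu']^*.
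\end{align*}
We compute their pairing. By (\ref{coc}) we have $J_{12}J_{23}^{-1}=J_{12,3}^{-1}J_{1,23}$. Naturality of $J$ and (\ref{top}) then give
\[
\langle u'_\nu\xi,u_\lambda x\rangle=
\frac{\kappa(\mu,\lambda)\,\kappa(\nu,\lambda+\mu)}{\kappa(\nu,\mu')\,\kappa(\nu+\mu',\lambda)}\;
\ell^*_{\nu+\mu'+\lambda}\bigl[\pi(\phi^\nu_\xi\ot1)(1\ot\psi^\lambda_x)\iota\bigr]\ell_{\nu+\mu+\lambda}.
\]
The bracket is a morphism of simple modules. It vanishes if $\mu\neq\mu'$. If $\mu=\mu'$, evaluation on the highest vector shows that it is the scalar $\xi(x)$, and the fraction is $1$. So $\langle u'_\nu\xi,u_\lambda x\rangle=\xi(x)$ in all cases.

It follows that $u_\lambda$ is invertible and independent of $\lambda$. It is natural in $V$, so it defines $u\in\widehat U$. This element maps $V[\mu]$ into $g$-degree $|\mu|$, and $uv_\lambda=\ell_\lambda$. Replace $J$ by $\Delta(u)^{-1}J(u\ot u)$. Now $g$-degree and degree coincide, so $J$ has degree zero. Moreover $\ell_\lambda=v_\lambda$, $\ell_\lambda^*=v_\lambda^*$, and the maps $u_\lambda,u'_\lambda$ become identities. This means that
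\begin{align}
v^*_{\lambda+\mu}\,\phi\,J(v_\lambda\ot y)&=\kappa(\lambda,\mu)\,v^*_{\lambda+\mu}\,\phi(v_\lambda\ot y),\label{e1}\\
(1\ot v^*_\lambda)J^{-1}\psi\,v_{\lambda+\mu}&=\kappa(\mu,\lambda)^{-1}(1\ot v_\lambda^*)\,\psi\,v_{\lambda+\mu}\label{e2}
\end{align}
for all $\phi:V_\lambda\ot V\to V_{\lambda+\mu}$ and $\psi:V_{\lambda+\mu}\to V\ot V_\lambda$, with $\lambda$ large.

Let $\nu\in X^+$ be arbitrary and $\xi\in(V_\nu\ot V)[\nu+\mu]^*$. Apply (\ref{coc}) to $v_\lambda\ot v_\nu\ot y$, and then apply $v^*_{\lambda+\nu+\mu}\phi^\lambda_\xi$. By (\ref{top}) and (\ref{e1}),
\[
\kappa(\lambda,\nu)\,\kappa(\lambda+\nu,\mu)\,\xi(v_\nu\ot y)=\kappa(\lambda,\nu+\mu)\,\xi\bigl(J(v_\nu\ot y)\bigr).
\]
This is the first identity in (\ref{norm}). Next let $x\in(V\ot V_\nu)[\mu+\nu]$. Apply the inverse of (\ref{coc}) to $\psi^\lambda_xv_{\lambda+\nu+\mu}$, and then apply $1\ot v_\nu^*\ot v_\lambda^*$. By (\ref{top}) and (\ref{e2}),
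\[
\kappa(\mu+\nu,\lambda)^{-1}(1\ot v_\nu^*)J^{-1}x=\kappa(\nu,\lambda)^{-1}\kappa(\mu,\nu+\lambda)^{-1}(1\ot v_\nu^*)x .
\]
This is the second identity. Finally, Lemma 2 with $J'=J$ and $u=g$ shows that $g$ is diagonal, so $g=q^{2\rho}$.
\end{pf}

\begin{stat}{Proposition 4}
A normal twist has the form $J=\kappa\Phi$, where $\Phi=1+\sum_{n>0}\Phi_n$ and $\Phi_n\in N^+_n\ot N^-_n$.
\end{stat}
\begin{pf}
The element $\Phi=\kappa^{-1}J$ is a twist for $\tD$, and in this proof tensor products are formed with $\tD$. Let $a$ be an element of degree $n$ in the first leg of $\Phi$. Apply the cocycle equation to a vector whose first factor is $v_\nu$. By (\ref{norm}) we get
\[
\tD(a)(v_\nu\ot x)=v_\nu\ot ax .
\]
Let $h:V\to V'$ be a nonzero $N^+$-linear map of weight $\nu$. By (\ref{cop}), $h$ is a highest weight vector of the module $\Hom_\C(V,V')$. Hence $h=\phi(v_\nu\ot\cdot)$ for a morphism $\phi:V_\nu\ot V\to V'$, and so $ah=ha$.

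As an $N^+$-module, $W_\lambda$ is $N^+/\sum_\alpha N^+E_\alpha^{\langle\lambda,\alpha^\vee\rangle+1}$. For large $\lambda$ there is thus a unique $a_\lambda\in N_n^+$ with $aw_\lambda=a_\lambda w_\lambda$; it is zero if $n<0$. The $N^+$-linear maps $W_{\lambda+\nu}\to W_\lambda$ show that $a_\lambda$ does not depend on $\lambda$. Every weight vector of every module is the image of $w_\lambda$ under some $h$ as above, for large $\lambda$. Hence $a=a_\lambda\in N^+_n$.

For $b$ in the second leg, the other identity in (\ref{norm}) gives $(1\ot v^*_\nu)\tD(b)=b(1\ot v_\nu^*)$. A nonzero $N^-$-linear map $V'\to V$ of weight $-\nu$ is a lowest weight vector of the other internal Hom. So it equals $(1\ot v_\nu^*)\psi$ for a morphism $\psi:V'\to V\ot V_\nu$, and it commutes with $b$. The previous argument, with $V_\lambda$ in place of $W_\lambda$, gives $b\in N^-$. The constant term of $\Phi$ is $1$ by (\ref{norm}).
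\end{pf}

\sect{5}{The legs of the twisted $R$-matrix}

In this section $J=\kappa\Phi$ is normal and $g=q^{2\rho}$. Put $\Psi=\Theta\Phi$ and $R'=R_{21}^{-1}$. Then
\begin{equation}\label{R}
R=\Phi_{21}^{-1}\,p\,\Psi,\qquad R'=\Psi_{21}^{-1}\,p_{21}^{-1}\,\Phi .
\end{equation}
Since $v_\lambda^*F_\alpha=0$ and $w_\lambda^*E_\alpha=0$, we have
\begin{align}
(v^*_\lambda\ot1)R&=R^-_{-\lambda}(v^*_\lambda\ot1)\Psi,& (v^*_\lambda\ot1)R'&=R^+_{-\lambda}(v^*_\lambda\ot1)\Phi,\label{s1}\\
(1\ot w^*_\lambda)R&=R^+_{-\lambda}(1\ot w^*_\lambda)\Psi,& (1\ot w^*_\lambda)R'&=R^-_{-\lambda}(1\ot w^*_\lambda)\Phi.\label{s2}
\end{align}
For large $\lambda$, every functional on $N_n^+$ has the form $x\mapsto v^*_\lambda(xz)$ with $z\in V_\lambda$. Likewise every functional on $N^-_n$ has the form $y\mapsto w_\lambda^*(yz)$ with $z\in W_\lambda$.

Let $A\subset N^-$ be the second leg of $\Phi$, and let $B\subset N^+$ be the first leg of $\Psi$. Our aim is to prove that $B=N^+$. Let $\cP\subset U$ be the algebra generated by $A$, $B$ and $\T$.

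\begin{stat}{Lemma 3}
The spaces $A$ and $B$ are subalgebras spanned by weight vectors, and $\cP$ is a left coideal: $\Delta(\cP)\subset U\ot\cP$.
\end{stat}
\begin{pf}
Write $\Phi=\sum x_i\ot y_i$, where the $x_i$ are linearly independent, the $y_i$ form a basis of $A$, and all have definite degree. The third factor of $(\tD\ot1)(\Phi)\Phi_{12}$ lies in $A$. Hence so does the third factor of
\[
(1\ot\tD)(\Phi)\,\Phi_{23}=\sum_{i,j}x_i\ot\tD(y_i)(x_j\ot y_j).
\]
This sum is finite once the degrees of the outer factors are fixed. We have $\tD(y_i)\in N^-U^0\ot N^-$, so the triangular decomposition of the middle factor separates the terms. We get $\tD(y_i)(1\ot y_j)\in U\ot A$ for all $i,j$. Thus $A$ is a subalgebra and $\tD(A)\subset U\ot A$. For $y\in A$ with weight components $y_{-\beta}$, the part of $\tD(y)$ in $U^0\ot N^-$ is $\sum R^-_\beta\ot y_{-\beta}$. The $R^-_\beta$ are distinct, so $y_{-\beta}\in A$.

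By (\ref{hex}), $\Psi$ is a twist for $\overline\Delta=\Theta\tD\Theta^{-1}=p^{-1}\tD^{\rm op}p$. This coproduct is given by (\ref{cop}) with $R^+$ and $R^-$ interchanged. The same argument, applied to the first factor of $(\overline\Delta\ot1)(\Psi)\Psi_{12}$, shows that $B$ is a subalgebra spanned by weight vectors and that $\overline\Delta(B)\subset B\ot U$. Conjugation by a bicharacter multiplies a tensor product of weight vectors by a scalar and an element of $\T\times\T$. Hence $\Delta(A)$ and $\Delta(B)$ lie in $U\ot\cP$.
\end{pf}

\begin{stat}{Lemma 4}
{\rm(a)} A $\cP$-stable line in $V_\lambda$ must be $\C v_\lambda$. {\rm(b)} The subspace $Bw_\nu\subset W_\nu$ is $\cP$-stable for every $\nu\in X^+$.
\end{stat}
\begin{pf}
(a) The line is spanned by a vector $v$ of some weight $\mu$. By (\ref{R}) and Lemma 3, it is stable under the first leg of $R$. So $\check R(v\ot z)=hz\ot v$ for an operator $h$ on $V_\lambda$. Formula (\ref{tr}) gives $hgv=q^{c(\lambda)}v$. Thus $v\ot v$ is an eigenvector of $\check R^2$ with eigenvalue $q^{2c(\lambda)-2|\mu|}$.

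The eigenvalues of $\check R^2$ are the numbers $q^{c(\nu)-2c(\lambda)}$, where $V_\nu\subset V_\lambda\ot V_\lambda$. Their exponents are at most $c(2\lambda)-2c(\lambda)=2(\lambda,\lambda)$. Hence $|\mu|\ge|\lambda|$, and $\mu=\lambda$.

(b) Let $L$ be the first leg of $R$. It is an algebra by the hexagon identity. Passing to dual modules shows that $L$ is also the first leg of $R^{-1}$, that is, the second leg of $R'$. By (\ref{s1}) and (\ref{s2}), for each $x\in A\cup B$ we have $R^+_{-\lambda}x\in L$ for large $\lambda$. This includes $x=1$. So the finite-dimensional space $Lw_\nu$ is stable under $R^+_{-\lambda}$, under its inverse, and hence under $A$ and $B$. On the other hand, $R^{-1}=\Psi^{-1}p^{-1}\Phi_{21}$ shows that $Lw_\nu\subset Bw_\nu$. Thus $Lw_\nu=Bw_\nu$, and this space is $\T$-stable by Lemma 3.
\end{pf}

The next lemma uses standard techniques for coideal subalgebras; compare \cite{Le,HK}.

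\begin{stat}{Lemma 5}
If a $\cP$-stable subspace $M$ of a module is stable under $f_\alpha$, then it is stable under $e_\alpha$.
\end{stat}
\begin{pf}
For any $\T$-stable subspace $M$ put $\sigma(M)=\sum_\mu\dim M[\mu]\,\mu$. Let $\cP_M$ be the sum of all left coideals of $U$ that preserve $M$. It is a subalgebra containing $\T$. It contains $e_\gamma$ or $f_\gamma$ exactly when that element preserves $M$.

\smallskip
{\it Step 1. If $M$ is stable under $f_\gamma$ but not under $e_\gamma$, then $(\sigma(M),\gamma)<0$.}
For $n=\langle\mu,\gamma^\vee\rangle\ge0$ the map $f_\gamma^n:M[\mu]\to M[s_\gamma\mu]$ is injective. So $(\sigma(M),\gamma)\le0$, with equality only if all these maps are bijective. In that case each $x\in M[\mu]$ can be written as $x_0+f_\gamma x'$ with $x'\in M[\mu+\gamma]$ and $f_\gamma^{n+1}x_0=0$, which means $e_\gamma x_0=0$. Then $M$ is spanned by $f_\gamma$-strings through weight vectors killed by $e_\gamma$, so it is $e_\gamma$-stable.

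\smallskip
{\it Step 2. Reflections.}
Lusztig's operator $t_\gamma\in\widehat U$ maps $V[\mu]$ onto $V[s_\gamma\mu]$ and normalizes $U$. It satisfies $\Delta(t_\gamma)=(t_\gamma\ot t_\gamma)Y$, where $Y=\sum_{n\ge0}\Theta^0_{n\gamma}$ is a series in $e_\gamma\ot f_\gamma$ \cite[5.3.4, 37.1]{Lu}. Suppose $f_\gamma\in\cP_M$, and let $x\in\cP_M$. Then $Y\Delta(x)Y^{-1}$ belongs to $U\ot U$. Each of its components with a fixed weight in the first factor is a finite sum of elements of $U\ot\cP_M$. Hence $t_\gamma\cP_Mt_\gamma^{-1}$ is a left coideal, and it is contained in $\cP_{t_\gamma M}$.

Start with the subspace $M$ of the lemma. As long as the current subspace is stable under some $f_\gamma$ but not under $e_\gamma$, apply $t_\gamma$ to it. By Step 1 the degree of $\sigma$ increases strictly, so the process stops. We obtain $M'=tM$, where $t$ lifts some $w\in\cW$, and $t\cP t^{-1}\subset\cP':=\cP_{M'}$. Put $I=\{\gamma\in\Gamma:f_\gamma\in\cP'\}$. Then $e_\gamma\in\cP'$ for all $\gamma\in I$.

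\smallskip
{\it Step 3. We have $\cP'\subset\sum_{\beta\in\N I}U^-_{-\beta}U^0U^+$.}
Suppose that $x\in\cP'$, of weight $\eta$, is not in this space. Write $x=\sum x_\beta$ with $x_\beta\in U^-_{-\beta}U^0U^+_{\beta+\eta}$. Choose $\beta\notin\N I$ of maximal degree with $x_\beta\ne0$. Write $x_\beta=\sum y_{s,z}\,s\,z$, where $s\in\T$ and $z$ runs over a basis of $U^+_{\beta+\eta}$. By maximality, the part of $\Delta(x)$ with first factor in $U^0U^+_{\beta+\eta}$ is
\[
\sum K_\beta^{-1}s\,z\ot y_{s,z}\,s\,K_{\beta+\eta}.
\]
So all $y_{s,z}$ lie in $\cP'$. Thus $\cP'$ contains a nonzero $y\in U^-_{-\beta}$ with $\beta\notin\N I$. Now choose such a pair $y,\beta$ with $|\beta|$ minimal.

Let $\partial_\gamma$ and $\partial'_\gamma$ be the skew derivations of $U^-$ that extract the coefficient of $f_\gamma$ from the first and from the second factor of the coproduct. We use three standard facts \cite[1.2.13, 1.2.15, 3.1.6]{Lu}. On each weight space, $\partial'_\gamma\partial_\delta$ is proportional to $\partial_\delta\partial'_\gamma$. The common kernel of either family is $\C$. The commutator $[e_\gamma,y]$ is a combination, with nonzero coefficients, of $\partial_\gamma y$ and $\partial'_\gamma y$ multiplied by elements of $\T$.

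The coideal property gives $\partial_\gamma y\in\cP'$ for all $\gamma$. Hence also $\partial'_\gamma y\in\cP'$ for $\gamma\in I$. By minimality, $\partial_\gamma y=\partial'_\gamma y=0$ for $\gamma\in I$. Choose $\delta$ with $\partial_\delta y\neq0$. Then $\delta\notin I$, and $\beta-\delta\in\N I$ by minimality. It follows that every $\partial'_\gamma$ kills $\partial_\delta y$. So $\beta=\delta$ and $f_\delta\in\cP'$, a contradiction.

\smallskip
{\it Step 4.}
Take $\lambda\in X^+$ whose stabilizer is the parabolic subgroup $\cW_I$. By Step 3, $\cP'$ preserves $\C v_\lambda$. So $\cP$ preserves the line through $t^{-1}v_\lambda$, and Lemma 4(a) gives $w\in\cW_I$. The weight $\sigma(M')=w\sigma(M)$ is $\cW_I$-invariant, because $M'$ is stable under $e_\gamma$ and $f_\gamma$ for $\gamma\in I$. Therefore $\sigma(M')=\sigma(M)$, and the process of Step 2 made no move. This is the assertion of the lemma.
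\end{pf}

\begin{stat}{Proposition 5}
Every component $\Psi_n\in N_n^+\ot N_n^-$ is a nondegenerate tensor.
\end{stat}
\begin{pf}
We need $B=N^+$. By Lemma 3 it suffices to show that $E_\alpha\in B$ for all $\alpha\in\Gamma$. Suppose not. Then $B$ has no component of weight $\alpha$, and neither has the first factor of $\Psi=\Theta\Phi$. So the corresponding component of $\Phi$ is $-E_\alpha\ot F_\alpha$, and $f_\alpha\in\cP$. Take $\nu\in X^+$ with $(\nu,\alpha)>0$. The subspace $Bw_\nu$ is $\cP$-stable by Lemma 4(b). It contains $w_\nu$ but not $e_\alpha w_\nu$. This contradicts Lemma 5.
\end{pf}

\sect{6}{Classification of twists}

\begin{stat}{Theorem 1}
Let $G$ be a connected complex reductive group, and let $q\in\C^\times$ not be a root of unity. Every twist is gauge equivalent to $J_{\tau,\kappa}$ for a Belavin--Drinfeld triple $\tau$ and a compatible bicharacter $\kappa$. Moreover, $J_{\tau,\kappa}\sim J_{\tau',\kappa'}$ if and only if $\tau=\tau'$ and $\kappa,\kappa'$ have the same alternation. Thus the classes of twists correspond bijectively to the pairs $(\tau,\omega)$, where $\omega$ is an alternating bicharacter of $X$ satisfying (\ref{comp}).
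\end{stat}
\begin{pf}
By Proposition 3 we may assume that $J=\kappa\Phi$ is as in Section 5. By Proposition 5 there are unique linear maps $T:N^-\to N^-$ and $T':N^+\to N^+$, preserving degrees, such that
\begin{equation}\label{T}
\Phi=(1\ot T)\Psi=(T'\ot1)\Psi .
\end{equation}
We shall identify them with the maps of Section 3.

\smallskip
{\it The maps $T,T'$ are multiplicative.}
For $z\in V_\lambda$ put $l_\lambda(z)=(v_\lambda^*\ot1)R(z\ot1)$, and define $l'_\lambda(z)$ in the same way from $R'$. By (\ref{s1}), if $l_\lambda(z)=R^-_{-\lambda}y$, then $l'_\lambda(z)=R^+_{-\lambda}T(y)$. Every $y\in N^-$ occurs here for large $\lambda$. The hexagon identity $J_{12}^{-1}(\Delta\ot1)(R)J_{12}=R_{13}R_{23}$ and (\ref{top}) give
\[
l_\lambda(z)\,l_\nu(z')=\kappa(\lambda,\nu)^{-1}\,l_{\lambda+\nu}\bigl(\pi J(z\ot z')\bigr).
\]
The same formula holds for $l'$, since $R'$ satisfies the same hexagon identity. Comparing the two, we find for $y,y'\in N^-$ and large $\nu$ that
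\[
T\bigl(R^-_\nu\,y\,R^-_{-\nu}\;y'\bigr)=R^+_\nu\,T(y)\,R^+_{-\nu}\;T(y').
\]
Take $y'=1$. We see that $T$ intertwines conjugation by $R_\nu^-$ with conjugation by $R_\nu^+$. The general case then says that $T$ is multiplicative. We also see that $T(F_\alpha)$ can have a component of weight $-\gamma$ only if $p(\gamma,\nu)p(\nu,\alpha)=1$ for all large $\nu$, that is, only if
\begin{equation}\label{link}
R^+_\alpha=R^-_\gamma .
\end{equation}
The same argument, with (\ref{s2}) and the other hexagon identity, shows that $T'$ is multiplicative.

\smallskip
{\it The triple.}
Equations (\ref{T}) now read
\begin{equation}\label{abrr}
\Phi=(1\ot T)(\Theta)\,(1\ot T)(\Phi)=(T'\ot1)(\Theta)\,(T'\ot1)(\Phi).
\end{equation}
Since $(1\ot T)\Phi=(T'\ot T)\Psi=(T'\ot1)\Phi$, we get $(1\ot T)\Theta=(T'\ot1)\Theta$. The map $T'$ takes words of length at least two to combinations of such words. Comparing the coefficients of $E_\alpha$, we see that $T(F_\alpha)$ is a linear combination of the generators $F_\gamma$. By (\ref{link}) and the injectivity of $\beta\mapsto R^\pm_\beta$, there is a bijection $\tau:\Gamma_1\to\Gamma_2$, with which $\kappa$ is compatible, such that
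\[
T(F_\alpha)=c_\alpha F_{\tau\alpha}\quad(\alpha\in\Gamma_1,\ c_\alpha\neq0),\qquad T(F_\alpha)=0\quad(\alpha\notin\Gamma_1).
\]
By Lemma 1, $\tau$ is a Belavin--Drinfeld triple. A power of $T$ therefore kills all generators, and iteration of (\ref{abrr}) gives
\[
\Phi=(1\ot T)(\Theta)\,(1\ot T^2)(\Theta)\cdots .
\]
Conjugation by $s\ot s$, $s\in\T$, is a gauge transformation. It multiplies $c_\alpha$ by $s(\alpha-\tau\alpha)$. The weights $\alpha-\tau\alpha$ are linearly independent, so we can make all $c_\alpha=1$. Hence $J\sim J_{\tau,\kappa}$.

\smallskip
{\it Uniqueness.}
Choose a linear function $h:X\to\mathbb Q$ with all $h(\alpha-\tau\alpha)>0$. For $J=J_{\tau,\kappa}$, the elements $Q$ and $S(Q)$ in (\ref{g}) have degree zero. Each is the function $\mu\mapsto\kappa(\mu,\mu)^{-1}$ plus terms that strictly raise $h$. So $Q^{-1}S(Q)$ is unipotent, and $g$-degree coincides with degree.

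Consequently, an equivalence $u$ between $J_{\tau,\kappa}$ and $J_{\tau',\kappa'}$ preserves degrees. By Lemma 2 the alternations agree and $u$ is a function on $X$. For $\alpha,\gamma\in\Gamma$, the component of $J_{\tau,\kappa}$ whose factors have weights $\alpha$ and $-\gamma$ is nonzero exactly when $\gamma=\tau^k\alpha$ for some $k\ge1$. This relation is not changed by $u$, and it determines $\tau$. So $\tau=\tau'$.

Conversely, let $\kappa'$ have the same alternation as $\kappa$. By the last assertion of Proposition 3 and what we have just proved, $J_{\tau,\kappa}\sim J_{\tau',\kappa'}$ for some $\tau'$, and then $\tau'=\tau$. Finally, every alternating bicharacter of a lattice is an alternation.
\end{pf}

\noindent
{\bf Remark.} Equation (\ref{abrr}) is the modified ABRR equation of \cite{ESS,IO}. There it is written down for a given triple. The proof shows that every twist satisfies such an equation in a suitable gauge.

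\sect{7}{Roots of unity}

Let $\cA=\Z[{\bf q}^{\pm1}]$, and let $\cO_\cA$ be Lusztig's form of the quantized function algebra \cite[\S\S1, 3]{Lu2}. It is a finitely generated Hopf algebra over $\cA$ with a distinguished basis. It is a union of subcoalgebras spanned by finite subsets of this basis, which we call {\it finite} subcoalgebras. For any $q\in\C^\times$ let $\cO_q$ be its specialization. A twist is now a normalized invertible element of $(\cO_q\ot\cO_q)^*$ satisfying (\ref{coc}), and $u$ in (\ref{gauge}) is a unit of $\cO_q^*$. If $q$ is not a root of unity, these are the previous definitions.

The twists $J_{\tau,\kappa}$ make sense for all $q$. Indeed, $\Theta^0_\beta$ lies in the tensor product of the divided power forms \cite[24.1.6]{Lu}. On each weight space, $T$ is the relabelling $f_\alpha\mapsto f_{\tau\alpha}$ up to Cartan factors and values of $\kappa$. So the values of $J_{\tau,\kappa}$ on the basis are regular functions on the set of pairs $(q,\kappa)$ satisfying (\ref{comp}). This set is a closed subgroup of a torus, and it maps onto $\C^\times$ under $(q,\kappa)\mapsto q$. Hence the pairs with $q$ not a root of unity are dense, and (\ref{coc}) holds everywhere.

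For a twist $J$, let $(\cO_q)_J$ be the left comodule algebra $\cO_q$ with the product
\[
x\cdot_Jy=x_{(1)}y_{(1)}\,J(x_{(2)},y_{(2)}).
\]
Gauge equivalences $u$ correspond to isomorphisms $x\mapsto x_{(1)}u(x_{(2)})$ of these comodule algebras. We pass to roots of unity by means of a finite presentation, an idea used for autoequivalences in \cite{DEN}.

\begin{stat}{Lemma 6}
There is a finite subcoalgebra $D\subset\cO_\cA$ such that, for every $q$, two twists that agree on $D_q\ot D_q$ are equivalent.
\end{stat}
\begin{pf}
We first show that $\cO_\cA$ is finitely presented, by the argument of \cite[I.8]{BG}. Let $C$ be a finite subcoalgebra that generates it. Regard $C$ as a module, order its basis by decreasing degree, and let $t_{ac}$, $1\le a,c\le r$, be its matrix coefficients. The $R$-matrix can be normalized to be defined over $\cA$ \cite[32.1]{Lu}. The $RTT$ relations express $t_{ac}t_{bd}$ as a unit times $t_{bd}t_{ac}$, plus multiples of $t_{a'c}t_{b'd}$ with $a'>a$ and of $t_{bd'}t_{ac'}$ with $c'<c$. Give $t_{ac}$ the filtration degree $3^{2r}-3^{r+a-c}$. When $a-c\ge b-d$, the additional terms have lower filtration degree. So, in the associated graded of the algebra defined by the $RTT$ relations, the generators commute up to units. That algebra is therefore Noetherian, and its quotient $\cO_\cA$ is finitely presented.

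Choose $k$ such that the relations among the generators $C$ follow from those of length at most $k$. Let $D$ contain all products of at most $k$ elements of $C$. Fix $q$ and $J$. Let $\mathcal F$ be the tensor bialgebra of $C_q$, and let $I$ be the kernel of $\mathcal F_{\le k}\to\cO_q$. Pull $J$ back to $\mathcal F$. The space $I$ is a coideal, and $J^{\pm1}$ vanish when either argument lies in the ideal it generates. Hence $I$ generates the same ideal in $\mathcal F$ and in $\mathcal F_J$.

The algebra map $\theta:\mathcal F\to\mathcal F_J$ that is the identity on $C_q$ is bijective in each length, because $J$ is invertible. So $(\cO_q)_J\cong\mathcal F/(\theta^{-1}I)$ as a comodule algebra. The space $\theta^{-1}I$ depends only on the restriction of $J$ to $D_q\ot D_q$.
\end{pf}

\begin{stat}{Theorem 2}
For fixed $G$ and form $(\cdot,\cdot)$, the conclusions of Theorem 1 hold for all $q\in\C^\times$ outside a finite set of roots of unity.
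\end{stat}
\begin{pf}
Suppose that they fail at distinct $q_1,q_2,\dots$. Fix a nonprincipal ultrafilter on $\N$; ``almost all'' refers to it. The ultrapower of $\C$ is a field isomorphic to $\C$, and $q=[q_n]$ is not a root of unity. So Theorem 1 applies to $q$. On basis elements, the identities defining twists and equivalences involve only finite sums. Hence twists $J_n$ at $q_n$ define a twist $[J_n]$ at $q$, and $[J_{\tau,\kappa_n}]=J_{\tau,[\kappa_n]}$.

We claim that $[J_n]\sim[J'_n]$ if and only if $J_n\sim J'_n$ for almost all $n$. For the ``if'' part take the ultraproduct of the equivalences. Conversely, let $u$ be an equivalence, and let $D'$ be a finite subcoalgebra containing $D\cdot D$. The restriction of $u$ to $D'$ is represented by functionals $u_n$. For almost all $n$ they are invertible and satisfy (\ref{gauge}) on $D_{q_n}\ot D_{q_n}$. Extend $u_n$ to $\cO_{q_n}$ so that it is the counit on the simple subcoalgebras not contained in $D'_{q_n}$. The extension is invertible on the coradical, hence invertible. Lemma 6 now gives $J_n\sim J'_n$.

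There are finitely many triples. A bicharacter is given by finitely many numbers, and (\ref{comp}) amounts to finitely many equations. By the claim, counterexamples at the $q_n$ would thus give a counterexample to Theorem 1 at $q$.
\end{pf}

\noindent
{\bf Remark.} The proof gives no bound on the exceptional set. Some exceptions are necessary, as the Jordanian twist of $SL_2$ at $q=1$ shows.

\medskip
Now let $G$ be simple and simply connected, and let $q$ have odd order $\ell$, prime to $3$ in type $G_2$. Then $\cO_q$ contains $Z=\cO(G)$ as a central Hopf subalgebra \cite{DL}. For $x\in G$ let $\mathfrak m_x\subset Z$ be its maximal ideal, and put $H(x)=\cO_q/\mathfrak m_x\cO_q$. The Hopf algebra $H=H(1)$ is dual to the small quantum group $u_q(\mathfrak g)$. The $H(x)$ are $H$-bi-Galois objects, and cotensoring with them gives the action of $G$ on the category of $u_q(\mathfrak g)$-modules considered in \cite{AG,DEN,Ne}. The specialization of $\Theta^0$ lies in $u_q(\mathfrak g)^{\ot2}$. Hence $J_{\tau,\kappa}$ is a twist of $u_q(\mathfrak g)$ whenever $\kappa^\ell=1$. Up to conventions, these are the twists of \cite{Ne}.

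\begin{stat}{Corollary}
Let $\ell$ be sufficiently large. The fiber functor of any twist of $u_q(\mathfrak g)$ is isomorphic to the action of an element of $G$, followed by the fiber functor of some $J_{\tau,\kappa}$ with $\kappa^\ell=1$.
\end{stat}
\begin{pf}
Pull the twist $J$ back to $\cO_q$. Multiplication by elements of $Z$ is unchanged by $J$, so $Z$ is central in $(\cO_q)_J$. Theorem 2 gives an isomorphism $\varphi:(\cO_q)_J\to(\cO_q)_{J'}$ with $J'=J_{\tau,\kappa}$. It preserves every subcoalgebra, so $Z$ is central in $(\cO_q)_{J'}$ too.

The highest matrix coefficients $z_\lambda=v_\lambda^*(\,\cdot\,v_\lambda)$ of the Weyl modules satisfy $z_\lambda\cdot_{J'}z_\nu=\kappa(\lambda,\nu)z_{\lambda+\nu}$, and $z_{\ell\lambda}\in Z$. Hence $\omega^\ell=1$. By Theorem 2 we may take $\kappa=\omega^{(\ell+1)/2}$, and then $J'$ also comes from $H$. Now $\varphi$ restricts to an automorphism of the algebra $Z$, so $\varphi(\mathfrak m_1)=\mathfrak m_x$ for some $x\in G$. Passing to quotients, we obtain an isomorphism of left Galois objects $H_J\cong H(x)_{J'}\cong H(x)\,\square_H\,H_{J'}$. The right side represents the stated composition.
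\end{pf}

\sect{8}{Examples}

\noindent
{\bf i) The group $SL_3$} (compare \cite{Oh}). Let $(\alpha_i,\alpha_i)=2$. An alternating bicharacter is determined by its value $z=\omega(\varpi_1,\varpi_2)$ on the fundamental weights, and $\alpha_1-\alpha_2=3(\varpi_1-\varpi_2)$. The empty triple gives one class for each $z\in\C^\times$. The Cremmer--Gervais triple $\alpha_1\mapsto\alpha_2$ requires $z^3=q$, and the triple $\alpha_2\mapsto\alpha_1$ requires $z^3=q^{-1}$. So exactly six classes of twists do not come from the torus.

\medskip
\noindent
{\bf ii) Hecke symmetries.} Let $\check R$ be a skew-invertible solution of the braid relation on $\C^n\ot\C^n$ with $(\check R-q)(\check R+q^{-1})=0$, where $q$ is not a root of unity. Suppose that its exterior algebra has Poincar\'e series $(1+t)^n$. {\it Then, after a change of basis in $\C^n$,
\[
\check R={\rm flip}\circ(J_{\tau,\kappa})_{21}^{-1}\,\cR\,J_{\tau,\kappa}
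\]
in the vector representation, for some compatible pair $\tau,\kappa$ for $GL_n$ with its standard form.}

Indeed, Ph\`ung H\^o Hai \cite{Ha} proved that Hecke symmetries with the same parameter and the same bi-rank have braided equivalent comodule categories, by an equivalence that matches the defining comodules. Here the bi-rank is $(n,0)$. So $\check R$ is the image of the standard braiding under a fiber functor for quantum $GL_n$. This functor preserves the dimensions of the exterior powers, hence of all modules. It is therefore given by a twist, and Theorem 1 applies.

\begin{thebibliography}{99}
\bibitem{BD} A.~A.~Belavin, V.~G.~Drinfeld, {\it Triangle equations and simple Lie algebras}, Soviet Sci. Rev. C {\bf 4} (1984).
\bibitem{Ho} T.~J.~Hodges, {\it Nonstandard quantum groups associated to certain Belavin--Drinfeld triples}, Contemp. Math. {\bf 214} (1998).
\bibitem{ESS} P.~Etingof, T.~Schedler, O.~Schiffmann, {\it Explicit quantization of dynamical $r$-matrices for finite dimensional semisimple Lie algebras}, J. Amer. Math. Soc. {\bf 13} (2000); arXiv:math/9912009.
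\bibitem{IO} A.~P.~Isaev, O.~V.~Ogievetsky, {\it On quantization of $r$-matrices for Belavin--Drinfeld triples}, arXiv preprint, October 2000.
\bibitem{Ne} C.~Negron, {\it Small quantum groups associated to Belavin--Drinfeld triples}, arXiv:1701.00283.
\bibitem{KPS} E.~Karolinsky, A.~Pianzola, A.~Stolin, {\it Classification of quantum groups via Galois cohomology}, arXiv:1806.05640.
\bibitem{Bi} J.~Bichon, {\it The representation category of the quantum group of a non-degenerate bilinear form}, Comm. Algebra {\bf 31} (2003).
\bibitem{Oh} C.~Ohn, {\it Quantum $SL(3,\C)$'s with classical representation theory}, J. Algebra {\bf 213} (1999).
\bibitem{EO} H.~Ewen, O.~Ogievetsky, {\it Classification of the $GL(3)$ quantum matrix groups}, preprint (1994).
\bibitem{NT} S.~Neshveyev, L.~Tuset, {\it Autoequivalences of the tensor category of $U_q\mathfrak g$-modules}, Int. Math. Res. Not. (2012).
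\bibitem{NY} S.~Neshveyev, M.~Yamashita, {\it Classification of non-Kac compact quantum groups of $SU(n)$ type}, arXiv:1405.6574.
\bibitem{EN} P.~Etingof, D.~Nikshych, {\it Dynamical quantum groups at roots of 1}, Duke Math. J. {\bf 108} (2001).
\bibitem{DEN} A.~Davydov, P.~Etingof, D.~Nikshych, {\it Autoequivalences of tensor categories attached to quantum groups at roots of 1}, arXiv:1703.06543.
\bibitem{Lu} G.~Lusztig, {\it Introduction to Quantum Groups}, Birkh\"auser, 1993.
\bibitem{Bo} D.~W.~Boyd, {\it Kronecker's theorem and Lehmer's problem for polynomials in several variables}, J. Number Theory {\bf 13} (1981).
\bibitem{EV} P.~Etingof, A.~Varchenko, {\it Exchange dynamical quantum groups}, Comm. Math. Phys. {\bf 205} (1999).
\bibitem{Le} G.~Letzter, {\it Coideal subalgebras and quantum symmetric pairs}, in: New Directions in Hopf Algebras, Cambridge Univ. Press, 2002.
\bibitem{HK} I.~Heckenberger, S.~Kolb, {\it Homogeneous right coideal subalgebras of quantized enveloping algebras}, Bull. London Math. Soc. {\bf 44} (2012).
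\bibitem{Lu2} G.~Lusztig, {\it Study of a $\Z$-form of the coordinate ring of a reductive group}, arXiv:0709.1286.
\bibitem{BG} K.~A.~Brown, K.~R.~Goodearl, {\it Lectures on Algebraic Quantum Groups}, Birkh\"auser, 2002.
\bibitem{DL} C.~De Concini, V.~Lyubashenko, {\it Quantum function algebra at roots of 1}, Adv. Math. {\bf 108} (1994).
\bibitem{AG} S.~Arkhipov, D.~Gaitsgory, {\it Another realization of the category of modules over the small quantum group}, Adv. Math. {\bf 173} (2003).
\bibitem{Ha} Ph\`ung H\^o Hai, {\it On the representation categories of matrix quantum groups of type $A$}, arXiv:math/0502399.
\end{thebibliography}

\end{document}
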